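\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{coro}[definition]{Corollary}

\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sone}{\mathbb S^1}

\title{Viterbo's conjecture for convex bodies in $\R^4$ with a circle symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Viterbo's conjecture bounds the least action of a closed characteristic on the boundary of a convex body in terms of the volume. It is false in general, and true for bodies invariant under the Hopf action. We determine all linear circle actions on $\C^2$ for which it holds. If the weights are $(2,3)$, $(3,4)$, $(4,5)$ or $(5,6)$, there is an invariant smooth convex body violating the conjecture. For every other action, all normalized symplectic capacities coincide on invariant convex bodies. As applications, we describe the case of bodies with infinitely many symmetries, and we obtain counterexamples in $\R^{2n}$ invariant under a torus of dimension $n-1$.
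\end{abstract}

\section{Introduction}

Let $\lambda=\frac12\sum_j(x_j\,\mathrm dy_j-y_j\,\mathrm dx_j)$ be the radial Liouville form on $\R^{2n}=\C^n$. A convex body is a compact convex set with non-empty interior. When its boundary is smooth, the kernel of $\mathrm d\lambda$ defines an oriented line field on the boundary. The closed integral curves of this line field are the closed characteristics, and the action of such a curve is the integral of $\lambda$ along it.

\subsection{The systolic ratio of a convex body}

The systole $\sys(X)$ of a smooth convex body $X\subset\R^{2n}$ is the least action of a closed characteristic on $\partial X$. It is monotone under inclusion and extends continuously to all convex bodies, where it is also known as the Ekeland--Hofer--Zehnder capacity. The systolic ratio of $X$ is
\[
\rho(X)=\frac{\sys(X)^n}{n!\,\vol(X)},
\]
where $\vol$ is the Euclidean volume. It equals $1$ for the ball $B(a)=\{\pi|z|^2\le a\}$.

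A normalized capacity is a function on subsets of $\R^{2n}$ that is monotone under inclusion, invariant under symplectomorphisms, homogeneous of degree two, and equal to $a$ on both $B(a)$ and $Z(a)=\{\pi|z_1|^2\le a\}$. The smallest one is the Gromov width $c_B$, the supremum of those $a$ for which a symplectomorphism maps $B(a)$ into the set. The largest one is the cylindrical capacity $c_Z$. Viterbo's conjecture \cite{Vit} predicted that $\rho(X)\le1$ for every convex body. Its strong form predicted that all normalized capacities agree with $\sys$ on convex bodies. In dimension four, Abbondandolo, Edtmair and Kang \cite{AEK} proved that
\begin{equation}\label{eq:AEK}
c_Z(X)=\sys(X)\qquad\text{for every convex body }X\subset\R^4,
\end{equation}
so that the strong form amounts to the inequality $c_B\ge\sys$.

Both forms were disproved by Haim-Kislev and Ostrover \cite{HKO}, with a product of two pentagons. Since the conjecture does hold for very symmetric bodies, they asked how far the symmetry assumptions can be relaxed. The question is taken up again in \cite{CT}, where Chaidez and Tanny prove that $\rho\le 1$ for convex bodies in $\R^4$ invariant under the quaternion group. We answer it for continuous groups of linear symmetries of $\R^4$.

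\subsection{Invariant convex bodies and the main result}

\paragraph{Notations.}
We write $\Sone=\R/\Z$, and $\Z_p$ for the group of $p$-th roots of unity. Every effective linear symplectic circle action on $\C^2$ is conjugate to
\[
t\cdot(z_1,z_2)=(e^{2\pi ipt}z_1,\,e^{2\pi iqt}z_2)
\]
for some coprime integers $(p,q)$, called its weights. We regard $(p,q)$, $(q,p)$ and $(-p,-q)$ as the same pair. The following cases have been treated before.
\begin{itemize}
\item For the Hopf action, with weights $(1,1)$, the strong conjecture holds by an argument of Ostrover, see \cite{GHR}. Melo, Ramos and Vicente \cite{MRV} extended this to dynamically convex domains and to non-linear free actions of Hopf type.
\item For the anti-Hopf action, with weights $(1,-1)$, Vialaret \cite{Via} proved that $\rho\le1$. The equality of capacities is left open in \cite{MRV}, where it is noted that the method used there does not seem to apply to this action.
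\item For bodies invariant under the whole torus, the strong conjecture holds in every dimension \cite{GHR,CGH}.
\end{itemize}
The two actions above are the only ones that are free away from the origin. To our knowledge, neither form of the conjecture had been decided for any other weights.

We call the four pairs
\[
(2,3),\qquad(3,4),\qquad(4,5),\qquad(5,6)
\]
\emph{exceptional}. Our main result is the following.

\begin{thm}\label{thm:main}
Consider the circle action on $\C^2$ with weights $(p,q)$.
\begin{itemize}
\item If $(p,q)$ is not exceptional, then every invariant convex body $X$ satisfies
\[
c_B(X)=c_Z(X)=\sys(X).
\]
In particular, $\sys(X)^2\le2\vol(X)$.
\item If $(p,q)$ is exceptional, then there is an invariant convex body $X$, with smooth and positively curved boundary, such that
\[
\sys(X)^2>2\vol(X).
\]
In particular, $c_B(X)<c_Z(X)$.
\end{itemize}
\end{thm}

\begin{remark}
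\begin{itemize}
\item The two forms of the conjecture are thus valid for exactly the same actions.
\item The balls in the first statement are embedded equivariantly. The characteristic flows in the second statement are integrable, since they preserve the moment map.
\item The list of exceptions stops at $(5,6)$ for an elementary reason: five pairwise disjoint equal discs can touch a smaller disc, whereas six cannot.
\item We do not compute the supremum of $\rho$ in the exceptional cases, and we do not consider non-linear actions.
\end{itemize}
\end{remark}

\subsection{Applications}

\subsubsection{Convex bodies with infinitely many symmetries}

\begin{coro}
Let $X\subset\R^4$ be a convex body whose group $\mathcal G$ of affine symplectic symmetries is infinite. Then all normalized capacities agree on $X$, unless the identity component of $\mathcal G$ is conjugate to one of the four exceptional circles.
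\end{coro}

\begin{proof}
The group $\mathcal G$ is compact and fixes the barycenter of $X$, so it is conjugate to a subgroup of $U(2)$. If its identity component is not a circle, then it contains a maximal torus or $SU(2)$, hence a circle with weights $(1,-1)$. In all cases Theorem \ref{thm:main} applies.
\end{proof}

\subsubsection{Torus symmetries in higher dimensions}

The counterexamples of \cite{HKO} in $\R^{2n}$ are invariant under a torus of dimension $n-2$, while there is no counterexample invariant under a linear symplectic torus of dimension $n$ \cite{GHR,CGH}. The remaining dimension behaves as follows.

\begin{coro}
For every $n\ge2$, there is a convex body in $\R^{2n}$ with $\rho>1$ that is invariant under a subtorus of $U(n)$ of dimension $n-1$.
\end{coro}

\begin{proof}
Let $X\subset\C^2$ be given by the second statement of Theorem \ref{thm:main}, scaled to have systole $1$, and let $f$ be the square of its gauge function. The body $\{(z,z')\in\C^2\times\C^{n-2}: f(z)+\pi|z'|^2\le1\}$ has the required symmetry. It is the $2$-product of $X$ and a ball with the same systole, and the systolic ratio is multiplicative for such products \cite[Theorem 1.2]{HKO2}.
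\end{proof}

\subsection{A sketch of the proof}

Our starting point is the method of \cite{Via}, which builds on \cite{ABHSrev}. A family of invariant tori, indexed by the value $k$ of the moment map, is encoded in a function $J(k)$ called a potential. Rational values of $J'$ give closed characteristics, and minimizing the sum of $J$ and a suitable linear function bounds $J$ from below in terms of the systole. In \cite{Via} this bound is integrated to estimate the volume. We proceed as follows.
\begin{itemize}
\item We read the bound on $J$ pointwise. It says that each reduced space of $X$ has at least the area of the corresponding reduced space of a ball, and this yields an equivariant embedding (Section \ref{sub:embedding}). Building equivariant ball embeddings from moment map data is in the spirit of \cite{KT}. This suffices when the weights are not both positive.
\item For positive weights, the reduced spaces are spheres with holes. Each hole has its own potential, and only the total area matters. Convexity forces every hole to grow at a definite rate, so that the function to be minimized cannot increase while there are several holes. This argument fails only for the weights $(m,m+1)$ with $m\ge2$, in the presence of exactly $m$ holes permuted cyclically.
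\item These $m$ holes eventually merge into a necklace, and the area they surround is then added to theirs. For $m\ge6$ this gain is large enough to conclude.
\item For $m\le5$ it is not, and the necklace produces the counterexample. We pass from a planar Hamiltonian to a domain in $\C^2$ as in \cite{ABHS,Edt}. The idea of placing the wells of the Hamiltonian in regions permuted by a rotation, so that they create no short orbit, comes from \cite{ABHS,ABHS2}. The new point is to do so while keeping the domain convex and invariant.
\end{itemize}

\section{Generalities on \texorpdfstring{$\Sone$}{S1}-invariant convex bodies}

Let $X$ be an invariant convex body, and set $a=\sys(X)$. The barycenter of $X$ is a fixed point, which we move to the origin. We write $X=\{f\le1\}$, where $f$ is invariant and positively homogeneous of degree two. From now on, we call $X$ \emph{smooth} if $f$ is smooth with positive definite Hessian away from the origin. By averaging, smooth invariant bodies are dense among invariant ones.

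The Hamiltonian vector field of $f$ is $i\nabla f$. Since $\lambda(i\nabla f)=f$, the action of an orbit on $\partial X$ equals its period. The circle action is generated by the moment map
\[
H(z)=\pi\left(p|z_1|^2+q|z_2|^2\right),
\]
which is preserved by the flow of $f$.

\begin{prop}\label{prop:crit}
Let $X$ be smooth, and let $z$ be a critical point of $H|_{\partial X}$ that is not fixed by the action. Then $\nabla H(z)=H(z)\nabla f(z)$, and $\Sone\cdot z$ is a closed characteristic of action $|H(z)|/n$, where $n$ is the order of the stabilizer of $z$.
\end{prop}

\begin{proof}
The two gradients are proportional, and the factor is found by pairing with $z$. Hence $\Sone\cdot z$ is a characteristic. The integral of $\lambda$ along $t\mapsto t\cdot z$ is $H(z)$, and this loop covers the orbit $n$ times.
\end{proof}

For the weights $(1,1)$ this gives $\min_{\partial X}H\ge a$, that is, $B(a)\subset X$. This is Ostrover's argument. In what follows we assume that $p\ne q$.

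\section{Potentials and ball embeddings}

\subsection{A slice and its potentials}

Assume that $p\ge1$. For $k\in\R$, set
\[
\Delta_k=\{w\in\C: q\pi|w|^2<k\},\qquad x_k(w)=\sqrt{\frac{k-q\pi|w|^2}{p\pi}}.
\]
The map $(k,t,w)\mapsto t\cdot(x_k(w),w)$, defined for $w\in\Delta_k$, is a covering of degree $p$ of $\{z_1\ne0\}$. In these coordinates,
\[
H=k,\qquad\lambda=k\,\mathrm dt+\lambda_\C,
\]
where $\lambda_\C$ is the Liouville form of the $w$-plane. Two points of $\Delta_k$ give the same $\Sone$-orbit exactly when they differ by an element of $\Z_p$. We call $\Delta_k$ the \emph{slice} at level $k$. The function $E_k(w)=f(x_k(w),w)$ is $\Z_p$-invariant, and for smooth $X$ the flow of $f$ reads
\[
\dot k=0,\qquad\dot t=\partial_kE_k(w),\qquad\dot w=i\nabla E_k(w).
\]

Let $c_k$ be a smooth family of simple closed curves, each of them a regular component of $\{E_k=1\}$. Its \emph{potential} $J(k)$ is the area enclosed by $c_k$ in $\C$. We set $\epsilon=1$ if the flow runs along $c_k$ counterclockwise, and $\epsilon=-1$ otherwise. We write $\tau$ for the time needed to go once around $c_k$, and $\vartheta$ for the increase of $t$ during that time. The next lemma adapts the results of \cite[Section 3.3]{Via} to arbitrary weights.

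\begin{lemma}\label{lem:potential}
We have $\vartheta=-\epsilon J'(k)$ and $\tau=\epsilon\,(J(k)-kJ'(k))$. Assume moreover that $c_k$ is $\Z_p$-invariant, and set
\begin{equation}\label{eq:Q}
Q(k)=\frac{k+(p-q)J(k)}{p}.
\end{equation}
If $Q'(k)=0$, then $\partial X$ carries a closed characteristic of action $|Q(k)|$.
\end{lemma}

\begin{proof}
As $k$ varies, $c_k$ moves outwards with normal speed $-\epsilon\,\partial_kE_k/|\nabla E_k|$. Since $|\dot w|=|\nabla E_k|$, integrating along $c_k$ gives $J'=-\epsilon\vartheta$. Integrating $\lambda$ along the trajectory gives $\tau=k\vartheta+\epsilon J$.

If $c_k$ is invariant, then after time $\tau/p$ the coordinate $w$ has been multiplied by $e^{2\pi i\epsilon/p}$ and $t$ has increased by $\vartheta/p$. The trajectory therefore satisfies $z(\tau/p)=g\,z(0)$, where
\[
g=\left(e^{2\pi i\vartheta},\,e^{2\pi i(q\vartheta+\epsilon)/p}\right)
\]
belongs to the acting circle. If $Q'(k)=0$, then $\vartheta=\epsilon/(p-q)$, and $g=e^{2\pi i\vartheta}\,\mathrm{Id}$ has order $|p-q|$. Hence the trajectory closes up after time $|p-q|\tau/p=|Q(k)|$.
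\end{proof}

\subsection{From areas to ball embeddings}\label{sub:embedding}

In this section $p\ge1$ and $p>q$. Fix $a'>0$ and $k_0$ with $\max(0,qa')<k_0<pa'$. For $k\in[k_0,pa']$, the set $B(a')\cap\{H=k\}$ lies in $\{z_1\neq0\}$ and corresponds to the disc
\[
D_k=\left\{\pi|w|^2\le\frac{pa'-k}{p-q}\right\}\subset\Delta_k.
\]
These discs shrink as $k$ increases, and $H\le pa'$ on $B(a')$.

\begin{prop}\label{prop:embedding}
Let $Y$ be a relatively open, $\Z_p$-invariant subset of $[k_0,pa']\times\C$, with fibers $Y_k\subset\Delta_k$. Assume that $D_{k_0}\subset Y_{k_0}$, and that for all $k$:
\begin{itemize}
\item $Y_k/\Z_p$ is connected, and $0\in Y_k$ if $p\ge2$;
\item $\area(Y_k)>\area(D_k)$.
\end{itemize}
Then there is an equivariant symplectomorphism of $\C^2$ which preserves $H$, is the identity on $\{H\le k_0\}$, and maps $D_k$ into $Y_k$ at each level $k\in[k_0,pa']$.
\end{prop}

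\begin{proof}
We use a standard consequence of Moser's argument. In a connected surface, a smooth closed disc can be moved, by a compactly supported area-preserving isotopy, into any connected open subset of larger area. If a marked point is interior to both the disc and the subset, the isotopy can be chosen to fix a neighborhood of that point.

By compactness, there are a subdivision $k_0=l_0<\dots<l_n=pa'$ and bounded invariant open sets $V_j$ such that $\overline{V_j}\subset Y_k$ for $k\in[l_j,l_{j+1}]$, $V_j/\Z_p$ is connected, $0\in V_j$ if $p\ge2$, and $\area(V_j)>\area(D_{l_j})$. We construct a $\Z_p$-equivariant area-preserving isotopy $(\psi_k)$ of $\C$, starting at the identity, with $\psi_k(D_k)\subset Y_k$.

Suppose that it is defined up to $l_j$. Applying the fact above in $Y_{l_j}/\Z_p$, with the origin marked if $p\ge2$, we move $\psi_{l_j}(D_{l_j})$ into $V_j$ by an isotopy with compact support in $Y_{l_j}$. Both this support and $\psi_{l_j}(D_{l_j})$ lie in $Y_k$ for $k$ in a short interval $[l_j,l_j+\eta]$. We run the isotopy in the interior of that interval, and then keep $\psi_k$ constant until $l_{j+1}$. Since $D_k\subset D_{l_j}$, this completes the induction.

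The isotopy is generated by invariant Hamiltonians $g_k$ with compact support in $\Delta_k$, which we extend by zero for $k\notin[k_0,pa']$. For $s\in[0,1]$, set
\[
G_s(k,t,w)=(k-k_0)\,g_{k_0+s(k-k_0)}(w)\quad\text{for }k\ge k_0,
\]
and $G_s=0$ for $k\le k_0$. Since $\Delta_k$ increases with $k$, this extends by zero to a smooth $\Sone$-invariant function on $\C^2$. Its flow preserves $H$, and its time-one map induces $\psi_k$ on $\Delta_k$.
\end{proof}

\subsection{Weights that are not both positive}

In this section $p\ge1$, $q\le0$, and $X$ is smooth.

\begin{lemma}\label{lem:nocrit}
The function $H|_{\partial X}$ has no critical value in $]qa,pa[$.
\end{lemma}

\begin{proof}
If $q=0$, then $p=1$ and this follows from Proposition \ref{prop:crit}. Let $q<0$. By symmetry, it is enough to exclude a critical point $z$ with $0\le H(z)<pa$. Proposition \ref{prop:crit} gives $H(z)\ge a$, so that $p\ge2$. It also shows that the stabilizer of $z$ is not $\Z_p$, so that $z_2\ne0$. The subgroup $\Z_p$ fixes the first coordinate and rotates the second one. Averaging over it, convexity gives $f(z_1,0)\le f(z)$, and hence $\langle\nabla f(z),(0,z_2)\rangle\ge0$. But this quantity equals $2\pi q|z_2|^2/H(z)<0$.
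\end{proof}

\begin{prop}\label{prop:mixed}
For $k\in[0,pa[$, the set $\{E_k=1\}$ is a single $\Z_p$-invariant curve $c_k$, and its potential satisfies
\[
J(k)\ge\frac{pa-k}{p-q}.
\]
\end{prop}

\begin{proof}
We have to show that the function $Q$ of \eqref{eq:Q} is at least $a$. Note that $Q(k)\ge k/p$.

If $q=0$, the curves $c_k$ bound the convex sections of $X$ by the planes $z_1=\sqrt{k/\pi}$, with $E_0(w)=f(0,w)$. The curve $c_0$ lies in the fixed plane and is a closed characteristic, so that $Q(0)=J(0)\ge a$. If $Q$ took a value less than $a$, it would reach its minimum inside $]0,a[$, contradicting Lemma \ref{lem:potential}.

Let $q<0$. The set $\{E_0=1\}$ meets every ray from the origin exactly once. By Lemma \ref{lem:nocrit}, $\{E_k=1\}$ remains a single regular curve for $k\in\,]-\eta,pa[$, for some $\eta>0$. Exchanging the coordinates and reversing the action, we obtain in the same way a function $\tilde Q$ on $]qa,\eta[$, with $\tilde Q(k)\ge k/q$ for $k\le0$.

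The two functions agree near $k=0$. Indeed, $\lambda$ is closed on the torus $\partial X\cap\{H=k\}$. The $\Sone$-orbits have winding numbers $(p,q)$ in the two coordinates and period $k$. The curve $c_k$, oriented counterclockwise, has winding numbers $(0,1)$ and period $J(k)$. So $Q(k)$ is the period of the class with winding numbers $(1,1)$, and by symmetry so is $\tilde Q(k)$.

We thus obtain a smooth positive function on $]qa,pa[$ whose lower limit at both ends is at least $a$. Its critical values are at least $a$ by Lemma \ref{lem:potential}. It is therefore at least $a$ everywhere.
\end{proof}

\subsection{Positive weights}\label{sub:positive}

In this section $1\le p<q$, and $X$ is any invariant convex body. The quotient $S$ of $\C^2\setminus\{0\}$ by the circle action and by dilations is a sphere, with two poles $P_1=[1,0]$ and $P_2=[0,1]$. The ratio $F=H/f$ is a function on $S$, and a point $z\neq0$ is interior to $X$ exactly when $H(z)<F([z])$.

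For $k>0$, let $U_k$ be the connected component of $\{F>k\}$ containing $P_2$, with $U_k=\emptyset$ if $F(P_2)\le k$. The connected components of
\[
\{w\in\Delta_k:[x_k(w),w]\notin U_k\}
\]
are called the \emph{holes} at level $k$. We write $h(k)$ for their total area, and we set
\[
Q(k)=\frac{k-(q-p)h(k)}{p}.
\]
Since $\Delta_k$ has area $k/q$, we have $k/q\le Q(k)\le k/p$. The sets $U_k$ decrease with $k$, $U_k=\bigcup_{l>k}U_l$, and $[x_k(w),w]$ only depends on $w/\sqrt k$. Hence $h(k)/k$ is non-decreasing and right-continuous, and $Q$ is lower semicontinuous and right-continuous.

If $X$ is smooth and $k<F(P_2)$ is a regular value of $F$, the holes are smooth closed discs. The gradient of $E_k$ points into them, so the flow runs clockwise along their boundaries. The following lemma bounds their rate of growth.

\begin{lemma}\label{lem:growth}
If $X$ is smooth, the potential of the boundary of a hole at a regular level $k<F(P_2)$ satisfies $J'(k)\ge1/q$.
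\end{lemma}

\begin{proof}
For a $\tau$-periodic path $A$ of symmetric $4\times4$ matrices, let $\Psi$ solve $\dot\Psi=iA\Psi$ with $\Psi(0)=\mathrm{Id}$. Write $\iota(A)$ for the lower semicontinuous Conley--Zehnder index of $\Psi|_{[0,\tau]}$, $\hat\iota(A)$ for its mean index, and $\nu(A)=\dim\ker(\Psi(\tau)-\mathrm{Id})$. We use three standard properties, see \cite{Long,RS}:
\begin{itemize}
\item if $A_0\le A$, then $\iota(A_0)\le\iota(A)$;
\item $\iota(A)+\nu(A)\le\hat\iota(A)+2$;
\item if $\Psi(\tau)$ preserves a Lagrangian plane $L$, then $\hat\iota(A)$ is the Maslov index of the loop $\Psi(s)L$.
\end{itemize}

By Lemma \ref{lem:potential}, $\vartheta=J'(k)=(\tau+J(k))/k>0$. Suppose that $q\vartheta<1$. Let $z(s)$ be a trajectory of $f$ lying over the boundary $c_k$ of the hole. Then $\gamma(s)=(-\vartheta s/\tau)\cdot z(s)$ is a $\tau$-periodic orbit of $f-\frac\vartheta\tau H$. Let $A$ be the Hessian of this function along $\gamma$. By convexity,
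\[
A\ge A_0=-\tfrac\vartheta\tau\Hess H.
\]
Over the time $\tau$, the matrix $A_0$ generates two rotations whose angles $-2\pi p\vartheta$ and $-2\pi q\vartheta$ lie in $]-2\pi,0[$. Hence $\iota(A)\ge\iota(A_0)=-2$. Moreover, $i\nabla f(\gamma)$, $i\nabla H(\gamma)$ and, by homogeneity, $\gamma$ itself are three independent periodic solutions of the linearized equation. So $\nu(A)\ge3$, and $\hat\iota(A)\ge-1$.

On the other hand, $\gamma$ lies on the invariant Lagrangian torus over $c_k$. In this torus it is homotopic to the loop $(x,w)=(x_k(w(s)),w(s))$. Along that loop, the tangent plane is spanned by $(ipx,iqw)$ and $(\mathrm dx_k(\dot w),\dot w)$. The complex determinant of these two vectors is
\[
i\left(px\,\dot w+\frac{q^2}{px}\langle w,\dot w\rangle\,w\right).
\]
Up to the factor $i$, this is the image of $\dot w$ under a positive definite symmetric matrix. Its winding number is therefore that of $\dot w$, which is $-1$ for a clockwise simple closed curve. The Maslov index is twice this number, so $\hat\iota(A)=-2$. This is a contradiction.
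\end{proof}

\begin{prop}\label{prop:holes}
Let $k\ge\min F$.
\begin{enumerate}
\item If $p\ge2$, $l>k$ and $P_1\in U_l$, then $h(l)\ge h(k)+\frac pq(l-k)$.
\item If $p=1$, or $q\ge p+2$, or $P_1\notin U_k$, then $Q(k)\ge a$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $X$ is smooth and that $F$ has only non-degenerate critical orbits. Indeed, by the density of equivariant Morse functions \cite{Was}, $X$ is a limit of such bodies $X^j\subset X$. Then $F^j\le F$ and $F^j\to F$ uniformly. Hence $U_k^j\subset U_k$, and every compact subset of $U_k$ lies in $U_k^j$ for large $j$. It follows that $h^j(k)\to h(k)$ for every $k$, and that both statements pass to the limit.

The point $P_2$ is critical since $q\ge2$, so that $F(P_2)\ge qa$ by Proposition \ref{prop:crit}. Likewise $P_1$ is critical if $p\ge2$. At a regular level $k\in\,]\min F,F(P_2)[$, let $n\ge1$ be the number of holes. Lemma \ref{lem:growth} gives $h'(k)\ge n/q$. The group $\Z_p$ permutes freely the holes that do not contain $0$. For $p\ge2$, we thus have $n\equiv0\pmod p$ if $P_1\in U_k$, and $n\equiv1\pmod p$ otherwise. Since $h$ is non-decreasing, the first statement follows.

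For the second one, set $k_1=\min F$ if $p=1$ or $q\ge p+2$. In the remaining case, let $k_1$ be the least $k$ such that $P_1\notin U_k$. We must show that $Q\ge a$ on $[k_1,\infty[$. We first claim that at regular levels in $]k_1,F(P_2)[$,
\begin{equation}\label{eq:several}
n\ge2\quad\Longrightarrow\quad Q'\le0.
\end{equation}
It is enough to check that $n(q-p)\ge q$. If $p=1$, then $n(q-1)\ge2(q-1)\ge q$. If $p\ge2$ and $q\ge p+2$, then $n\ge p$ and $p(q-p)\ge q$. In the remaining case, $n\ge p+1=q$.

Suppose now that $Q$ takes a value less than $a$ on $[k_1,\infty[$. Since $Q$ is lower semicontinuous and $Q(k)\ge k/q$, it reaches its minimum on this interval. The largest minimizer $k_*$ satisfies $k_*<qa\le F(P_2)$. As $Q$ is right-continuous, $Q'$ takes positive values arbitrarily close to $k_*$ on the right. By \eqref{eq:several}, there is exactly one hole at levels slightly above $k_*$. The boundary of $U_{k_*}$ contains no local maximum of $F$, so three cases can occur.
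\begin{itemize}
\item \emph{It contains no critical point.} Then the hole varies smoothly for $k$ on both sides of $k_*$. In particular $k_*>k_1$, so $Q'(k_*)=0$. Being unique, the hole is $\Z_p$-invariant. Lemma \ref{lem:potential} gives a closed characteristic of action $Q(k_*)<a$.
\item \emph{It contains a saddle.} As $k$ decreases to $k_*$, the boundary of the hole approaches a zero of the vector field, so that $\tau\to\infty$. Hence $h'(k)=(\tau+h(k))/k\to\infty$, and $Q$ decreases immediately after $k_*$.
\item \emph{It contains a local minimum.} The unique hole is then born at this point, which is therefore fixed by $\Z_p$, and $h(k_*)=0$. Proposition \ref{prop:crit} gives a closed characteristic of action $k_*/p=Q(k_*)<a$.
\end{itemize}
Each case is contradictory.
\end{proof}

This leaves the weights $(m,m+1)$ with $m\ge2$, at the levels where the holes do not yet surround $P_1$.

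\begin{prop}\label{prop:six}
If $(p,q)=(m,m+1)$ with $m\ge6$, then $Q(k)\ge a$ for all $k\ge\min F$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:holes}, we may assume that $P_1\in U_k$. We use the coordinates $y=(\sqrt p\,z_1,\sqrt q\,z_2)$, in which $H=\pi|y|^2$. Let $s$ be the support function of $X$ in these coordinates, and let $\mathcal N$ be the set of unit vectors $v$ with $\pi s(v)^2\le k$. It is compact, invariant and non-empty. We replace $X$ by the larger invariant convex body
\[
\{H\le M\}\cap\bigcap_{v\in\mathcal N}\{\langle y,v\rangle\le s(v)\},\qquad M>\max\left(2k,\max\nolimits_XH\right).
\]
This does not decrease the systole. It does not change $\{F\le k\}$, and hence $Q(k)$, because every point of $\{H=k\}$ that is not interior to $X$ is separated from $X$ by one of these hyperplanes. For the new body and $k\le l<M$, the set $\{F\le l\}$ is the image in $S$ of the union of the spherical caps
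\[
C_v(l)=\{\pi|y|^2=l,\ \langle y,v\rangle\ge s(v)\},\qquad v\in\mathcal N.
\]
The angular radius $\beta<\pi/2$ of $C_v(l)$ satisfies
\begin{equation}\label{eq:radius}
\sin^2\beta\ge1-k/l.
\end{equation}

Let $k_1>k$ be the least level with $P_1\notin U_{k_1}$, and let $k<l<\min(k_1,M)$. Both poles lie in $U_l$, so the cap $C=C_v(l)$ avoids the coordinate axes. The element $g=(1,e^{2\pi i/m})$ belongs to the circle, and we claim that $C\cap gC=\emptyset$. Otherwise there is a path in $C$ from some point $y$ to $gy$. The cone over $C$ is convex and avoids the axes, so each of $\arg z_1$ and $\arg z_2$ changes by at most $\pi$ along this path. The changes are therefore $0$ and $2\pi/m$. Thus the angle $p\arg z_2-q\arg z_1$, which is well defined on $S\setminus\{P_1,P_2\}$, changes by $2\pi$. The path projects to a loop in $\{F\le l\}$ which separates the poles. This contradicts the connectedness of $U_l$.

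The claim gives $2|v_2|\sin(\pi/m)=|v-gv|>2\sin\beta$. Since $m\ge6$, we obtain
\begin{equation}\label{eq:kiss}
|v_2|>2\sin\beta.
\end{equation}
In particular $\sin\beta<1/2$, so that $l<4k/3$ by \eqref{eq:radius}, and therefore $k_1<M$. Moreover, \eqref{eq:kiss} gives $|v_2|>\sin2\beta$. So $v$ is at angular distance more than $2\beta$ from the circle $\{y_2=0\}$, and $C$ is at distance more than $\beta$ from it. Letting $l$ tend to $k_1$ and using \eqref{eq:radius}, we find that all the caps $C_v(k_1)$ avoid the open disc
\[
D=\left\{\frac{|y_2|^2}{|y|^2}<1-\frac k{k_1}\right\}\subset S.
\]
Thus $F>k_1$ on $D$. As $D$ is connected and contains $P_1$, it lies in $U_l$ for all $l<k_1$, and it is disjoint from $U_{k_1}$. Its area in $\Delta_{k_1}$ is $(k_1-k)/q$. By the first statement of Proposition \ref{prop:holes},
\[
h(k_1)\ge\lim_{l\to k_1^-}h(l)+\frac{k_1-k}q\ge h(k)+\frac{p+1}{q}(k_1-k)=h(k)+k_1-k.
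\]
Since $Q(l)=(l-h(l))/p$, this means that $Q(k)\ge Q(k_1)$. Finally, $Q(k_1)\ge a$ by the second statement of Proposition \ref{prop:holes}.
\end{proof}

\section{Proof of the main result}

\subsection{The non-exceptional weights}

\begin{proof}[Proof of the first statement of Theorem \ref{thm:main}]
By \eqref{eq:AEK} and by continuity, it is enough to map $B(a')$ into $X$ when $X$ is smooth and $a'<a$. The weights $(1,1)$ were dealt with after Proposition \ref{prop:crit}.

Assume first that $p\ge1$ and $q\le0$. At level $0$, the ball corresponds to a round disc of area $pa'/(p-q)$. By Proposition \ref{prop:mixed}, the curve $c_0$ encloses a larger area. Hence there is a $\Z_p$-equivariant area-preserving isotopy, with compact support in $\C\setminus\{0\}$, that moves this disc inside $c_0$. Let $g_s$ be its Hamiltonian, normalized to vanish near $0$. If $q=0$, we regard it as a function of $z_2$. If $q<0$, we consider $\chi(H)g_s(w)$, where $\chi$ equals $1$ near $0$ and has small support. This function vanishes near both axes, so it is smooth on $\C^2$.

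In both cases the time-one map $\Psi_0$ is equivariant and preserves $H$. The open set $W=\Psi_0^{-1}(\operatorname{int}X)$ contains $B(a')\cap\{H=0\}$, and hence $B(a')\cap\{|H|\le k_0\}$ for some small $k_0>0$. For $k\in[k_0,pa']$, the slice of $W$ at level $k$ is an invariant open disc of area $J(k)>(pa'-k)/(p-q)$. It contains $0$ if $p\ge2$. Proposition \ref{prop:embedding} moves $B(a')\cap\{H\ge k_0\}$ into $W$ without moving $\{H\le k_0\}$. If $q<0$, we do the same on $\{H\le-k_0\}$ after exchanging the coordinates and reversing the action. Composing these maps with $\Psi_0$ gives the result.

Assume now that $1\le p<q$. Propositions \ref{prop:holes} and \ref{prop:six} give $Q(k)\ge a$ for all $k\ge\min F$. Since $Q(k)\le k/p$, it follows that $\min F\ge pa$. Choose $k_0$ with $pa'<k_0<\min(pa,qa')$. Then $\{H\le k_0\}\subset\operatorname{int}X$. Moreover $Q(k)>a'$ for all $k\ge k_0$, because $Q(k)=k/p$ when $k<\min F$.

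We apply Proposition \ref{prop:embedding} with the two coordinates exchanged. For $k\in[k_0,qa']$, let $Y_k$ be the preimage of $U_k$ in the slice $\{z_2>0\}$. The two slices are area-preserving branched covers of the reduced space, of degrees $p$ and $q$. Therefore
\[
\area(Y_k)=\frac qp\left(\frac kq-h(k)\right)=\frac{qQ(k)-k}{q-p}>\frac{qa'-k}{q-p}.
\]
The sets $Y_k$ form an open family and contain $0$, their quotients $U_k\setminus\{P_1\}$ are connected, and $Y_{k_0}$ is the whole slice. They correspond to interior points of $X$. So Proposition \ref{prop:embedding} maps $B(a')$ into $X$.
\end{proof}

\subsection{The exceptional weights}

We fix $m\in\{2,3,4,5\}$ and set $\alpha=1+1/m$. The counterexample is built from the following planar Hamiltonian.

\begin{prop}\label{prop:planar}
There is a smooth $\Z_m$-invariant function $E\colon\C\to\R$ such that:
\begin{enumerate}
\item[(a)] $E=-\pi|w|^2/m$ outside a compact set;
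\item[(b)] $G=E+\alpha\pi|w|^2$ has positive definite Hessian everywhere;
\item[(c)] $E(0)\le0$, and every $\Z_m$-invariant simple closed curve contained in a set $\{E\ge e\}$ encloses an area at most $-me$;
\item[(d)] $\int_\C\left(E+\pi|w|^2/m\right)>0$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1: a necklace.}
Let $R=1/\sin(\pi/m)$ and $w_j=Re^{2\pi ij/m}$ for $1\le j\le m$. The unit discs centered at these points form a necklace in which neighbors are tangent. The region they surround has area
\[
b=m\cot(\pi/m)-(m-2)\pi/2.
\]
For our four values of $m$, one has $0\le b<\pi$, and $r=\sqrt{b/\pi}$ satisfies $r\le\cot(\pi/m)$. Define
\[
\Pi_0(w)=\pi|w|^2-b,\qquad\Pi_j(w)=\pi|w-w_j|^2-\pi,\qquad\Pi=\min_{0\le j\le m}\Pi_j,
\]
and let $D_j(s)=\{\Pi_j\le s\}$.

For $s\ge0$, the discs $D_1(s),\dots,D_m(s)$ have radius $u=\sqrt{1+s/\pi}$. Let $\Omega(s)$ be their union together with the region they surround. It is star-shaped, and in the sector $|\theta|\le\pi/m$ its boundary has the polar equation
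\begin{equation}\label{eq:polar}
|w|=R\cos\theta+\sqrt{u^2-R^2\sin^2\theta}.
\end{equation}
The right-hand side is at least $\cot(\pi/m)+\sqrt{s/\pi}$, so that $D_0(s)\subset\Omega(s)$ and $\Pi=s$ on $\partial\Omega(s)$. The area of $\Omega(s)$ is
\begin{equation}\label{eq:N}
N(s)=\pi u^2+mu^2\arcsin(1/u)+m\sqrt{u^2-1}+m\cot(\pi/m).
\end{equation}
Thus $N(0)=A_0:=m\pi+b$, and $N'(s)=1+\frac m\pi\arcsin(1/u)$ is decreasing and at most $m+1$. We extend $N$ by $N(s)=A_0+(m+1)s$ for $s\le0$. The result is concave and increasing, and we set
\[
E_1=-\frac1mN\circ\Pi.
\]

The function $E_1+\alpha\pi|w|^2$ is convex. Indeed, it is the maximum over $j$ of the functions $\alpha\pi|w|^2-N(\Pi_j)/m$. Each of them differs by an affine function from $\big((m+1)\Pi_j-N(\Pi_j)\big)/m$, which is a convex non-decreasing function of the convex function $\Pi_j$.

Next, $E_1$ satisfies (c). We have $E_1(0)=b-\pi<0$, and $\{E_1\ge-N(s)/m\}=\bigcup_jD_j(s)$. For $s\ge0$, this set lies in the topological disc $\Omega(s)$, of area $N(s)$. For $s<0$, the discs $D_1(s),\dots,D_m(s)$ are pairwise disjoint, so the complement of $\bigcup_jD_j(s)$ is connected. An invariant simple closed curve in this union therefore bounds a region contained in the union, and this region contains $0$. This forces $s\ge-b$, and the area is at most $m(\pi+s)+(b+s)=N(s)$.

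\medskip\noindent
\textbf{Step 2: the cut-off at infinity.}
For large $A$, write the boundary of the set $\Omega(s)$ of area $A$ as
\[
\pi|w|^2=A+\sigma(A,\theta).
\]
Then $\sigma(A,\cdot)$ has mean zero. By \eqref{eq:polar} and \eqref{eq:N}, in the closed sector $|\theta|\le\pi/m$ the function $\sigma/\sqrt A$ is analytic in $(A^{-1/2},\theta)$ up to $A^{-1/2}=0$. It is also even in $\theta$ and non-increasing in $|\theta|$. Let $\chi\colon\R\to[0,1]$ be smooth, equal to $1$ near $]-\infty,1]$ and to $0$ near $[2,\infty[$. For a large constant $\Lambda$, the curves
\[
\pi|w|^2=A+\chi(A/\Lambda)\,\sigma(A,\theta),\qquad A\ge\Lambda,
\]
foliate the exterior of the first one, and the curve with parameter $A$ encloses exactly the area $A$. We define $E_2=-A/m$ on these curves, and $E_2=E_1$ inside the first one. Then $E_2$ satisfies (a) and (c).

The function $G_2=E_2+\alpha\pi|w|^2$ is still convex, as we now check in the region $\Lambda\le A\le2\Lambda$. After rescaling $w$ by $\sqrt\Lambda$ and $A$ by $\Lambda$, the defining equation becomes $\pi|w|^2=A+O(\Lambda^{-1/2})$, in the $C^2$ sense on each closed sector. So $\Hess G_2=2\pi\,\mathrm{Id}+O(\Lambda^{-1/2})$ in each sector. On the ray $\theta=\pi/m$, the angular derivative of $G_2$ from the left has the sign of $\chi\,\partial_\theta\sigma\le0$. By reflection symmetry, the derivative from the right is non-negative. Hence $G_2$ is also convex across the rays.

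\medskip\noindent
\textbf{Step 3: the integral.}
Let $\Gamma=\int_\C(E_2+\pi|w|^2/m)$. Outside $\Omega(0)$, the level curve $\{E_2=-A/m\}$ encloses the area $A$, just as for $-\pi|w|^2/m$. Using also $N(s)\le A_0+(m+1)s$, we get
\[
\Gamma=\int_{\Omega(0)}E_1+\frac{A_0^2}{2m}\ \ge\ \alpha\int_{\Omega(0)}(-\Pi)-\frac{A_0^2}{2m}.
\]
Write $D_j=D_j(0)$. The integral of $-\Pi_j$ over $D_j$ is $\frac12\area(D_j)^2$, and
\begin{equation}\label{eq:gain}
\frac\alpha2\left(m\pi^2+b^2\right)-\frac{A_0^2}{2m}=\frac{(\pi-b)^2}2.
\end{equation}
For $m=2$, we have $b=0$ and $\Omega(0)=D_1\cup D_2$, so that $\Gamma\ge\pi^2/2$.

For $m\ge3$, we must account for the overlaps and the gaps between the discs. Each lens $D_0\cap D_j$ has a common chord at distance $d=(R^2+r^2-1)/(2R)$ from the origin, of half-length $\ell=\sqrt{r^2-d^2}$. Its area is
\[
L=r^2\arcsin(\ell/r)+\arcsin\ell-R\ell.
\]
On this lens, $\min(-\Pi_0,-\Pi_j)\le\pi(r^2-d^2)$. This bounds the amount counted in excess when the integrals over $D_0$ and $D_j$ are added.

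Since the areas of the $m+1$ discs add up to $A_0$, the uncovered part of $\Omega(0)$ has area $mL$. It lies in the union of the triangles with vertices $w_0=0$, $w_j$, $w_{j+1}$, where the outer vertices are numbered cyclically. For such a triangle, let $c$ be the point where the three functions $\Pi_i$ agree, so that $|c|=d/\cos(\pi/m)$. If $w=\sum t_iw_i$ is a convex combination of the vertices, then
\[
\Pi(w)\le\sum t_i\Pi_i(w)=\Pi_0(c)-\pi|w-c|^2\le\pi\left(|c|^2-r^2\right).
\]
Subtracting these two errors from \eqref{eq:gain}, we obtain
\[
\Gamma\ge\frac{(\pi-b)^2}2-(m+1)\,\pi L\,d^2\tan^2(\pi/m).
\]
The values, rounded to three decimals, are the following.
\[
\begin{array}{c|ccc|cc}
m&b&d&L&(\pi-b)^2/2&(m+1)\pi Ld^2\tan^2(\pi/m)\\ \hline
3&0.161&0.167&0.015&4.441&0.016\\
4&0.858&0.450&0.039&2.606&0.124\\
5&2.170&0.760&0.059&0.472&0.337
\end{array}
\]
Hence $\Gamma>0$ in all cases.

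\medskip\noindent
\textbf{Step 4: smoothing.}
Let $\kappa_\eta$ be a non-negative radial mollifier of small radius $\eta$, and set
\[
G_3=(1-\eta)\left(G_2*\kappa_\eta-\pi\int|w|^2\kappa_\eta\right)+\eta\pi|w|^2.
\]
This function is smooth and invariant, with positive definite Hessian. Both $G_2$ and $G_3$ equal $\pi|w|^2$ outside a disc independent of $\eta$, and $\eta'=\sup|G_3-G_2|$ tends to $0$ with $\eta$. Fix a smooth radial function $\chi_1\colon\C\to[0,1]$ with compact support, equal to $1$ near that disc. Set $G=G_3-\eta'\chi_1$ and $E=G-\alpha\pi|w|^2$. For small $\eta$, properties (a), (b) and (d) hold. Property (c) holds because $E\le E_2$.
\end{proof}

\begin{proof}[Proof of the second statement of Theorem \ref{thm:main}]
Let $E$ and $G$ be given by Proposition \ref{prop:planar}, and choose $C$ such that $G=\pi|w|^2$ for $|w|\ge C$. Writing $\theta_1=\arg z_1$, we define for small $\delta>0$
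\[
X_\delta=\left\{\pi|z_1|^2+\delta^2G\left(\delta^{-1}e^{-i\alpha\theta_1}z_2\right)\le1\right\}.
\]
The expression does not depend on the determination of $\theta_1$, since $G$ is $\Z_m$-invariant. The set $X_\delta$ differs from $B(1)$ only near the circle $\{\pi|z_1|^2=1,\ z_2=0\}$, so the ambiguity at $z_1=0$ plays no role. As $m\alpha=m+1$, it is invariant under the action with weights $(m,m+1)$.

Near that circle, where $|z_2|\le C\delta$, the Hessian of the defining function is block diagonal up to an error $O(\delta)$. Its blocks are $2\pi\,\mathrm{Id}$ and a rotated Hessian of $G$. By (b), the closed connected hypersurface $\partial X_\delta$ is positively curved for small $\delta$, so $X_\delta$ is convex. Integrating first in $|z_1|$, we obtain from (d) that
\[
\vol(X_\delta)=\frac12-\delta^4\int_\C\left(G-\pi|w|^2\right)<\frac12.
\]

It remains to prove that $\sys(X_\delta)\ge1$. The part of $\partial X_\delta$ where $|z_2|\ge C\delta$ is filled with Hopf circles of action $1$. On the complementary part, we use the flow of the defining function, with time parameter $s$. It satisfies $\dot\theta_1=2\pi$, and writing $z_2=\delta e^{i\alpha\theta_1}w$ gives $\dot w=i\nabla E(w)$. A closed orbit thus has an integer period $n$, and its action is $n(1+O(\delta^2))$. This exceeds $1$ if $n\ge2$. If $n=1$, then $w(s+1)=e^{-2\pi i/m}w(s)$, and the action is
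\[
\int_0^1\left(1-\delta^2G(w)\right)\mathrm ds+\delta^2\int_0^1\left(\alpha\pi|w|^2+\lambda_\C(\dot w)\right)\mathrm ds=1-\delta^2\left(e-\int_0^1\lambda_\C(\dot w)\,\mathrm ds\right),
\]
where $e$ is the constant value of $E$ along $w$.

If $w=0$, the action is at least $1$ by (c). Otherwise $w$ traces a $\Z_m$-invariant simple closed curve, enclosing some area $A$. In unit time it makes $j/m$ clockwise turns along this curve, for an integer $j\equiv1\pmod m$, possibly negative. So the action is $1-\delta^2(e+jA/m)$. By (b), the direction of $\dot w$ rotates with angular velocity
\[
\frac{\Hess E(\dot w,\dot w)}{|\dot w|^2}>-2\pi\alpha.
\]
Its total rotation in unit time is $-2\pi j/m$. Hence $j<m+1$, that is, $j\le1$. By (c), $e+jA/m\le e+A/m\le0$, and the action is again at least $1$. We conclude that $\sys(X_\delta)^2=1>2\vol(X_\delta)$.
\end{proof}

\end{document}
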